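\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}^d}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\weakto}{\rightharpoonup}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\begin{document}

\title[Navier-Stokes-Korteweg equations with finite energy data]{Global weak solutions to the Navier-Stokes-Korteweg equations for arbitrary finite energy data}
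\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Navier-Stokes-Korteweg equations on the torus in dimension $d\le3$, with degenerate viscosity and capillarity coefficient $\rho^\beta$, $-1\le\beta<1$. We show that every initial datum of finite energy generates a global solution in the sense of distributions. Vacuum is allowed, and there is neither drag nor singular pressure. The BD entropy of the datum may be infinite. The viscosity need not satisfy the BD relation: it may be anisotropic, and it is restricted only through its behaviour as $\rho\to0$ and $\rho\to\infty$. For the viscous stress $\rho Du$ and $-1\le\beta\le0$, the BD entropy becomes finite instantaneously, with a bound $C(1+1/t)$ which depends only on the energy. The proof rests on an estimate in which capillarity absorbs the failure of the BD relation, and on a Galerkin scheme with one additional scalar unknown which preserves this estimate.
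\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Our purpose is to construct global weak solutions of the Navier-Stokes-Korteweg system in $(0,\infty)\times\T$, $1\le d\le3$,
\begin{align}
&\partial_t\rho+\dive(\rho u)=0,\label{eq:mass}\\
&\partial_t(\rho u)+\dive(\rho u\otimes u)+\nabla\rho^\gamma=\dive\bS+\dive\bK,\label{eq:mom}
\end{align}
assuming only that the initial data
\begin{equation}\label{eq:id}
\rho|_{t=0}=\rho^0,\qquad \rho u|_{t=0}=m^0
\end{equation}
have finite energy. The unknowns are the density $\rho\ge0$ and the velocity $u$, and $\gamma>1$. The viscous stress is $\bS=\bA(\rho)Du$, where $\bA(\rho)$ is a positive self-adjoint operator on symmetric matrices. Isotropic fluids correspond to
\[
\bS=h(\rho)Du+g(\rho)\dive u\,\I .
\]
The Korteweg tensor $\bK$, see \cite{DS}, is the one associated with the capillarity coefficient $k(\rho)=\rho^\beta$, $-1\le\beta<1$. With
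\[
\sigma=\beta+2\in[1,3),\qquad \xi=\xi(\rho)=\tfrac2\sigma\rho^{\sigma/2},
\]
it is given by
\begin{equation}\label{eq:K}
\bK=\Big(\frac1\sigma\Delta\rho^\sigma-\frac{\beta+1}2|\nabla\xi|^2\Big)\I-\nabla\xi\otimes\nabla\xi,
\qquad \dive\bK=\rho\nabla\big(\rho^{\beta/2}\Delta\xi\big).
\end{equation}
For $\beta=0$ the capillary force is $\rho\nabla\Delta\rho$, and $\beta=-1$ gives the quantum Navier-Stokes equations.

The energy bounds $\nabla\xi\otimes\nabla\xi$ and $\rho u\otimes u$ only in $L^1$, which does not suffice to pass to the limit in these terms. The large data theory has therefore been built on the entropy of Bresch and Desjardins \cite{BD,BDL}. This requires two hypotheses: the algebraic relation
\begin{equation}\label{eq:BD}
g(\rho)=\rho h'(\rho)-h(\rho),
\end{equation}
and the finiteness of the initial entropy, which for $h=\rho$ means
\begin{equation}\label{eq:BDdata}
\nabla\sqrt{\rho^0}\in L^2(\T).
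\end{equation}
For $\bS=\rho Du$, solutions defined through test functions of the form $\rho\varphi$ were studied in \cite{BDL} for $\beta=0$ and in \cite{J} for $\beta=-1$. Solutions in the sense of distributions, without drag terms, were obtained in \cite{AS1,LV} for $\beta=-1$, by Antonelli and Spirito \cite{AS} for $\beta=0$, and recently by J\"ungel and Philipp \cite{JP} for all $\beta\in[-1,0]$. The last two results are the closest to ours, and both assume \eqref{eq:BDdata}. Nonlinear viscosities satisfying \eqref{eq:BD} are treated in \cite{BVY}, with $k$ proportional to $(h')^2/\rho$.

When $\beta>-1$, finite energy does not imply \eqref{eq:BDdata}. For $\beta=0$, for instance, \eqref{eq:BDdata} excludes the drop $\rho^0=(R^2-|x|^2)_+$, which has a nonzero contact angle. Whether finite energy is enough for existence is asked, already in one dimension, in \cite[Remark 1.3]{ABS}.

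Our main result, Theorem \ref{teo:main}, removes \eqref{eq:BDdata} and replaces \eqref{eq:BD} by asymptotic conditions. In particular it gives a global weak solution for every datum of finite energy in the following cases.
\begin{enumerate}
\item $\bS=\rho Du$ and $-1\le\beta\le0$, which is the whole range of \cite{AS,JP}. Here we also prove that $\|\nabla\sqrt{\rho(t)}\|_{L^2}^2\le C(1+1/t)$.
\item $\beta=0$, the viscosity lies between $c\rho$ and $C\rho^2$ for $\rho\ge1$, and near vacuum it either equals $\mu\rho\,\mathrm{Id}+O(\rho^{3/2})$ or lies between $c\rho^{5/3}$ and $C\rho^{4/3}$. Examples are $h=\rho$, $g=\rho^2$, and $h=\rho^\alpha$, $g=g_0\rho^\alpha$ with $\frac43\le\alpha\le\frac53$ and any $g_0>-1/d$.
\item $-1\le\beta\le-\frac12$, and the viscosity is any operator between $c\rho$ and $C\rho$.
\end{enumerate}
One would like to have (3) up to $\beta=0$, and we do not prove this. In particular, the case $\beta=0$, $h=g=\rho$ is not covered, nor are constant viscosities.

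The proof has three steps. First, we test \eqref{eq:mom} with $b(\rho)\nabla\log\rho$. The BD entropy corresponds to $b=h'$, for which \eqref{eq:BD} turns the viscous term into a time derivative. We choose $b$ in such a way that the part of the viscous term which is not a time derivative is controlled by the energy dissipation and by the capillary term. The capillary term also dominates the square of the entropy. This yields a Riccati inequality, and hence bounds which do not depend on the initial entropy.

Second, we need approximate solutions which satisfy both this estimate and the energy inequality. As in \cite{J,BDZ}, we apply the Galerkin method to an effective velocity, here $w=u+\theta\,b(\rho)\nabla\log\rho$. The new point is that $\theta=\theta(t)$ is an unknown, whose equation makes $b(\rho)\nabla\log\rho$ available as a test function. No higher order regularization is needed.

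Third, an auxiliary drag term is removed by truncating the velocity, a method due to Lacroix-Violet and Vasseur \cite{LV}. As in \cite{AS}, the density is truncated too, at a scale tied to that of the velocity. In our case this second truncation acts near vacuum.

Let us mention some other results on \eqref{eq:mass}--\eqref{eq:mom}. Solutions in the energy space, under smallness assumptions or for particular capillarities in low dimension, are studied in \cite{DD,H}, and the idea of gaining regularity of the density from the capillary term appears in \cite{H}. For the one-dimensional problem with power laws we refer to \cite{GL,ABS}. The weaker notion of dissipative solution is considered in \cite{BLS} for non-Newtonian stresses. Global strong solutions with large regular data, for suitably related viscosity and capillarity, are constructed in \cite{HMZ,GHMZ}.

\subsection*{Organization of the paper}
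Section \ref{sec:pre} contains the notion of solution, the main theorem, and the choice of the weight $b$. In Section \ref{sec:app} we solve the approximating system and derive its estimates. Section \ref{sec:main} is devoted to the passage to the limit.

\section{Preliminaries}\label{sec:pre}
\subsection{Notations}
The torus $\T$ has unit volume, and $\int$ denotes integration over it. We write $(\nabla u)_{ij}=\partial_ju_i$, and $Du$, $Au$ are the symmetric and antisymmetric parts of $\nabla u$. The space $L^p$ with its weak topology is $L^p_w$. The letter $Q$ always denotes a cylinder $(\tau,T)\times\T$ with $0<\tau<T<\infty$. We put $\cC=C_c^\infty((0,\infty))$, and we fix a smooth nonincreasing function $\kappa$ with $\kappa=1$ on $(-\infty,\frac12]$ and $\kappa=0$ on $[1,\infty)$.

The energy is
\[
E(\rho,m)=\int\frac{|m|^2}{2\rho}+\frac{\rho^\gamma}{\gamma-1}+\frac{|\nabla\xi(\rho)|^2}2 ,
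\]
where on $\{\rho=0\}$ the first term is $0$ if $m=0$ and $+\infty$ otherwise. Since $d\le3$, the Poincar\'e, Sobolev and H\"older inequalities give
\begin{equation}\label{eq:basic}
\|\xi\|_{H^1}+\|\rho\|_{L^{3\sigma}}+\|m\|_{L^{3/2}}\le C(E).
\end{equation}
We set $E_0=E(\rho^0,m^0)$. Positive constants $c,C$ depend only on $d,\gamma,\beta,\bA$, on an upper bound for $E_0$, and on their subscripts.

On $\{\rho>0\}$ we define
\[
q=\rho^{-\sigma/2}\nabla\xi,\qquad\nabla\rho=\rho q,
\]
so that $q=\nabla\log\rho$ for smooth positive densities. If $\chi'\in\cC$, then $\chi(\rho)$ is a Lipschitz function of $\xi$ and $\nabla\chi(\rho)=\chi'(\rho)\nabla\rho$. We recall that the derivatives of a Sobolev function vanish a.e.\ on its zero set.

\subsection{Definition of weak solutions and statement of the main result}
We assume that $\bA$ is continuous on $[0,\infty)$ and that, in the sense of quadratic forms,
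\begin{equation}\label{A0}\tag{A0}
c\rho\le\bA(\rho)\le C\rho^{\beta+2}\qquad\text{for }\rho\ge1.
\end{equation}
For $\rho\le1$ we require one of two conditions. The first is
\begin{equation}\label{A1}\tag{A1}
c\rho^{\frac{\beta+5}3}\le\bA(\rho)\le C\rho^{\frac{2\beta+4}3}.
\end{equation}
The second is that, for some $\mu>0$, some $\alpha$ with $\max\{1,1+\beta\}\le\alpha\le\frac{\beta+3}2$, and all symmetric matrices $Y$,
\begin{equation}\label{A2}\tag{A2}
\bA(\rho)\ge c\rho^\alpha,\qquad
\big|\bA(\rho)Y-\mu\rho^\alpha\big(Y+(\alpha-1)\tr Y\,\I\big)\big|\le C\rho^{\frac{\beta+3}2}|Y|.
\end{equation}
Thus on any compact set of positive densities $\bA$ is an arbitrary continuous, positive definite operator.

\begin{definition}\label{def:ws}
A weak solution of \eqref{eq:mass}--\eqref{eq:id} consists of a density $\rho\ge0$, a velocity $u$ and a matrix field denoted by $\nabla u$, the last two vanishing on $\{\rho=0\}$, with the following properties.
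\begin{enumerate}
\item Integrability. We have $\rho\in C([0,\infty);L^1)$ and $\rho u\in C([0,\infty);L^{3/2}_w)$, \eqref{eq:id} holds, $E(\rho,\rho u)$ is bounded in time, and $\zeta(\rho)\nabla u\in L^2(Q)$ for all $\zeta\in\cC$ and all $Q$.
\item Continuity equation. For all $\phi\in C_c^\infty([0,\infty)\times\T)$,
\[
\int\rho^0\phi(0)+\int_0^\infty\!\!\int\rho\,\partial_t\phi+\rho u\cdot\nabla\phi=0.
\]
\item Momentum equation. For all $\varphi\in C_c^\infty([0,\infty)\times\T;\R^d)$,
\begin{align*}
&\int m^0\cdot\varphi(0)+\int_0^\infty\!\!\int\rho u\cdot\partial_t\varphi+\big(\rho u\otimes u-\bA(\rho)Du+\nabla\xi\otimes\nabla\xi\big):\nabla\varphi\\
&\qquad+\int_0^\infty\!\!\int\Big(\rho^\gamma+\frac{\beta+1}2|\nabla\xi|^2\Big)\dive\varphi-\frac{\rho^\sigma}\sigma\Delta\dive\varphi=0.
\end{align*}
\item Velocity gradient. For all $\zeta\in\cC$, in the sense of distributions,
\begin{equation}\label{eq:grad}
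\nabla(\zeta(\rho)u)=\zeta(\rho)\nabla u+u\otimes\nabla\zeta(\rho).
\end{equation}
\item Energy inequality. For every $t\ge0$,
\[
E(\rho,\rho u)(t)+\int_0^t\!\!\int\bA(\rho)Du:Du\le E_0 .
\]
\end{enumerate}
\end{definition}

\begin{theorem}\label{teo:main}
Let $d\le3$, $\gamma>1$ and $-1\le\beta<1$. Assume \eqref{A0}, and either \eqref{A1} or \eqref{A2}. Then for all $\rho^0\ge0$ and $m^0$ with $E_0<\infty$, problem \eqref{eq:mass}--\eqref{eq:id} has a global weak solution.

If \eqref{A2} holds with $\alpha=1$, the solution can be chosen so that, for every $t>0$,
\begin{equation}\label{eq:smoothing}
\begin{aligned}
\int|\nabla\sqrt{\rho(t)}|^2&+\int_t^\infty\!\!\int\rho|\nabla u|^2+|\nabla^2\rho^{\sigma/2}|^2+|\nabla\rho^{\sigma/4}|^4+|\nabla\rho^{\gamma/2}|^2\\
&\le C\Big(1+\min\Big\{\frac1t,\ \|\nabla\sqrt{\rho^0}\|_{L^2}^2\Big\}\Big),
\end{aligned}
\end{equation}
where the last norm is allowed to be infinite.
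\end{theorem}

\begin{remark}
The stress $\bS=\mu\rho Du$ satisfies \eqref{A0} and \eqref{A2} with $\alpha=1$ for all $\beta\in[-1,0]$. By \eqref{eq:smoothing} and dominated convergence we may then let $\zeta(s)\to s$ in \eqref{eq:grad}, with $\zeta'$ bounded. For $\mathcal T=\sqrt\rho\,\nabla u$ this gives
\[
\sqrt\rho\,\mathcal T=\nabla(\rho u)-2\sqrt\rho\,u\otimes\nabla\sqrt\rho,
\]
which is the identity used to define the viscous stress in \cite{AS,JP}. If \eqref{eq:BDdata} holds, then \eqref{eq:smoothing} is uniform down to $t=0$, and we recover the existence theorems of those papers.
\end{remark}

\subsection{The weight and the coercivity estimate}
We fix one of the two hypotheses, choosing \eqref{A2} with $\alpha=1$ if it holds, and define
\[
\begin{array}{llll}
a=\sigma/3,&a_*=\sigma/3,&\nu=0&\text{under \eqref{A1}},\\[2pt]
a=\alpha-1,&a_*=\alpha/2,&\nu=\alpha\mu&\text{under \eqref{A2}}.
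\end{array}
\]
In the second case $\max\{0,\beta\}\le a\le(\sigma-1)/2$. Hence in both cases
\begin{equation}\label{eq:exp}
0\le a\le\frac\sigma3,\qquad 3a\ge\beta,\qquad
\max\Big\{a,\frac{\sigma+a}4\Big\}\le a_*\le\frac{\sigma-a}2,\qquad a_*<1.
\end{equation}
Given $L\ge1$, we set for $s>0$
\[
\mathsf a(s)=a\,\kappa\Big(\frac{\log s}L\Big),\qquad
b(s)=\exp\int_1^s\frac{\mathsf a(r)}r\,dr,\qquad
\psi(s)=\int_0^sb(r)\,dr .
\]
Then $b(s)=s^a$ for $s\le1$, and $b$ is nondecreasing and constant for large $s$. Since $0\le sb'/b\le1$, we have $\frac12sb\le\psi\le sb$.

The next lemma is proved by systematic integration by parts \cite{JM}. Related inequalities for pure powers can be found in \cite{DGG} for $\beta=0$, in \cite{GL} for $d=1$, and in \cite{JP} for $b=1$.

\begin{lemma}\label{lem:coer}
If $L$ is large enough, then for every smooth $\rho>0$
\[
\cD(\rho):=\int\rho^{\beta/2}\Delta\xi\,\Delta\psi(\rho)\ge c\int\rho^\sigma b(\rho)\big(|\nabla q|^2+|q|^4\big).
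\]
\end{lemma}

\begin{proof}
Write $\mathsf a=\mathsf a(\rho)$, $\omega=\rho^\sigma b(\rho)$ and $\ell=\sigma+\mathsf a$, so that $\nabla\omega=\ell\omega q$. Let $H=\nabla q$ and $G=H+\frac\ell3q\otimes q$. From $\nabla\xi=\rho^{\sigma/2}q$ and $\nabla\psi(\rho)=\rho bq$ we get $\cD=\int\omega J_0$, where
\[
J_0=(\tr G+P_1|q|^2)(\tr G+P_2|q|^2),\qquad P_1=\frac{3-\sigma+2\mathsf a}3,\quad P_2=\frac{\sigma-2\mathsf a}6 .
\]
Note that $P_1\ge(3-\sigma)/3>0$ and $P_2\ge\sigma/18$. We also compute
\begin{align*}
J_1&:=\omega^{-1}\dive(\omega|q|^2q)=|q|^2\tr G+2Gq\cdot q,\\
J_2&:=\omega^{-1}\dive\big(\omega(Hq-q\tr H)\big)=|G|^2-(\tr G)^2+\tfrac\ell3\big(Gq\cdot q-|q|^2\tr G\big).
\end{align*}
Put $c_2=\min\{1,2(P_1+P_2)/\ell\}$, $e=P_1+P_2-c_2\ell/2$ and $c_1=-c_2\ell/6-e/2$. Then
\begin{equation}\label{eq:sos}
\begin{aligned}
J_0+c_1J_1+c_2J_2={}&c_2|G|^2+(1-c_2)(\tr G)^2+P_1P_2|q|^4\\
&+\frac e2\,G:(|q|^2\I-2q\otimes q).
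\end{aligned}
\end{equation}
If $c_2<1$, then $e=0$. If $c_2=1$, then $0\le e=(6-4\sigma-\mathsf a)/6\le\frac13$. In this case $\sigma\le\frac32$, so $\sigma-2\mathsf a\in[\frac13,\frac32]$ and $P_1P_2\ge\frac4{81}$. Moreover, the last term of \eqref{eq:sos} is bounded in absolute value by
\[
\frac{\sqrt3}6|G||q|^2\le\frac12|G|^2+\frac1{24}|q|^4,
\]
and $\frac1{24}<\frac4{81}$. In both cases \eqref{eq:sos} is at least $c_0(|H|^2+|q|^4)$, with $c_0>0$ depending only on $\sigma$.

The coefficients $c_1,c_2$ are Lipschitz functions of $\mathsf a$, and therefore $|\nabla c_i|\le C|q|/L$. An integration by parts gives
\[
\Big|\int\omega(c_1J_1+c_2J_2)\Big|\le\frac CL\int\omega\big(|H|^2+|q|^4\big),
\]
with $C$ independent of $L$. It suffices to take $L\ge2C/c_0$.
\end{proof}

From now on $L$ is fixed. We compare $\bA$ with the operator
\[
\bB(s)Y=\psi(s)Y+\big(sb(s)-\psi(s)\big)\tr Y\,\I,
\]
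whose coefficients satisfy \eqref{eq:BD}.

\begin{lemma}\label{lem:A}
For all $s>0$ and all symmetric $Y$,
\begin{gather}
\bA(s)\ge c\,sb(s),\qquad|(\bA(s)-\nu\bB(s))Y|^2\le C\frac{s^\sigma}{b(s)}\,\bA(s)Y:Y,\label{eq:S}\\
\|\bA(s)\|+\frac{s^\sigma}{b(s)}\le C\big(s^{2a_*}+s^\sigma\big).\label{eq:S2}
\end{gather}
\end{lemma}

\begin{proof}
The first inequality in \eqref{eq:S}, and \eqref{eq:S2}, follow from the hypotheses and \eqref{eq:exp}. For the remaining one we use
\[
|\bA Y|^2\le\|\bA\|\,\bA Y:Y,\qquad s^{\sigma+1}|Y|^2\le C\frac{s^\sigma}{b}\,\bA Y:Y .
\]
If $s\ge1$, then $\|\bA\|\le Cs^\sigma/b$ and $\|\bB\|^2\le Cs^2\le Cs^{\sigma+1}$. If $s\le1$, then \eqref{A1} gives $\|\bA\|\le Cs^\sigma/b$, while \eqref{A2} says exactly that $\|\bA-\nu\bB\|^2\le Cs^{\sigma+1}$.
\end{proof}

\section{Solutions of the approximating system and their properties}\label{sec:app}
\subsection{A priori estimates}
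For $\e\in[0,1]$ we introduce the total stress, an auxiliary drag and the dissipation,
\[
\Sigma=\bS+\bK-\rho^\gamma\I,\qquad F=\e\rho|u|^2u,\qquad \cV=\int\bA(\rho)Du:Du+\e\rho|u|^4 .
\]
The quantity we wish to control is
\[
\cG=\int_{\{\rho>0\}}b(\rho)\Big(\rho|\nabla u|^2+\rho^{-\sigma}|\nabla^2\rho^\sigma|^2+\rho^\sigma|q|^4+\rho^\gamma|q|^2\Big).
\]
In this section $\rho>0$ and $u$ are $C^1$ in time with values in $C^\infty(\T)$, and they solve \eqref{eq:mass}. With $D_t=\partial_t+u\cdot\nabla$, the residual of the momentum equation is
\[
\cR(v)=\int(\rho D_tu+F)\cdot v+\Sigma:\nabla v .
\]
We also set
\[
X=b(\rho)q=\frac{\nabla\psi(\rho)}\rho,\qquad B=\int\rho|X|^2,\qquad I=\int\rho u\cdot X+\frac\nu2B .
\]

\begin{lemma}\label{lem:apriori}
With constants independent of $\e$ and of the energy,
\begin{gather}
\frac{dE}{dt}+\cV=\cR(u),\qquad \frac{dI}{dt}+c\,\cG\le\cR(X)+C\cV,\label{eq:two}\\
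\frac\nu4B-CE\le I\le C(E+B),\qquad B^2\le C(1+E)\,\cG.\label{eq:I}
\end{gather}
\end{lemma}

\begin{proof}
The first identity is the usual energy balance, which follows from \eqref{eq:mass} and \eqref{eq:K}. Next, \eqref{eq:mass} gives $\partial_t\psi+\dive(\psi u)=-(\rho b-\psi)\dive u$. Taking the gradient, we obtain the identity of Bresch and Desjardins
\[
\int\rho D_tX\cdot v=\int\psi\,(\nabla u)^T:\nabla v+(\rho b-\psi)\dive u\dive v .
\]
We choose $v=u$ and $v=X$. Since $\nabla X$ is symmetric,
\[
\int\rho D_tX\cdot u=\int\bB Du:Du-\psi|Au|^2,\qquad \frac12\frac{dB}{dt}=\int\bB Du:\nabla X .
\]
By \eqref{eq:K}, $\int\bK:\nabla X=\cD$. Therefore
\begin{equation}\label{eq:identity}
\begin{aligned}
&\frac{dI}{dt}+\int\psi|Au|^2+\gamma\int b\rho^\gamma|q|^2+\cD\\
&\qquad=\cR(X)+\int\bB Du:Du-\int(\bA-\nu\bB)Du:\nabla X-\int F\cdot X .
\end{aligned}
\end{equation}
The first integral on the right is at most $C\cV$, by \eqref{eq:S}. Since $\nabla X=b(\nabla q+\mathsf a\,q\otimes q)$, the second is bounded, by \eqref{eq:S} and Lemma \ref{lem:coer}, by
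\[
C\cV^{1/2}\Big(\int\frac{\rho^\sigma}b|\nabla X|^2\Big)^{1/2}\le C\cV^{1/2}\cD^{1/2}\le\frac12\cD+C\cV .
\]
For the third we integrate by parts and use $\psi\le\rho b\le C\rho$:
\[
\Big|\int F\cdot X\Big|=\e\Big|\int\psi\big(|u|^2\dive u+2(Du)u\cdot u\big)\Big|\le C\cV .
\]
We add $\int\psi|Du|^2\le C\cV$ to \eqref{eq:identity}. As $\nabla^2\rho^\sigma=\sigma\rho^\sigma(\nabla q+\sigma q\otimes q)$, Lemma \ref{lem:coer} gives \eqref{eq:two}.

The bounds on $I$ follow from Young's inequality. When $\nu=0$ we use in addition that $\rho b^2\le C\rho^\sigma$, because $1\le\sigma\le1+2a$, so that $B\le CE$. Finally,
\[
B^2\le\int\rho^\sigma b|q|^4\int\rho^{-\beta}b^3,
\]
and $\rho^{-\beta}b^3\le C(1+\rho)$ because $-1\le\beta\le3a$.
\end{proof}

\subsection{The approximating system}
Let $V_N$ be the space of real trigonometric vector polynomials of degree at most $N$, and let $\eta\in(0,1]$. The unknowns are $\rho$, $w(t)\in V_N$ and $y(t)\in\R$. We put
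\[
\theta=e^{-y/\eta},\qquad u=w-\theta X,
\]
and we consider the system
\begin{align}
&\partial_t\rho+\dive(\rho w)=\theta\Delta\psi(\rho),\label{eq:g1}\\
&\eta\int\partial_tw\cdot v+\cR(v)=0\qquad\text{for all }v\in V_N,\label{eq:g2}\\
&y'+y_+^2+\cR(X)=0,\qquad y(0)=1.\label{eq:g3}
\end{align}
Equation \eqref{eq:g1} is exactly \eqref{eq:mass} for the velocity $u$, so Lemma \ref{lem:apriori} applies. We need the following consequence of classical parabolic theory.

\begin{lemma}\label{lem:par}
Let $\rho(0)>0$ be smooth, and let $(w,y)\in C([0,T];V_N\times\R)$ have norm at most $R$. Then \eqref{eq:g1} has a unique positive solution $\rho\in C^1([0,T];C^\infty(\T))$. The functions $\rho$, $1/\rho$ and each space derivative of $\rho$ are bounded in terms of $\rho(0),N,\eta,T,R$. The map $(w,y)\mapsto\rho$ is continuous into $C([0,T];C^j(\T))$ for every $j$.
\end{lemma}

\begin{proof}
Suppose first that $w,y$ are smooth. After a change of the time variable, $\theta=1$. The maximum principle bounds $\rho$ and $1/\rho$ in terms of $\|\dive w\|_{L^\infty}$, so the equation is uniformly parabolic. Existence, and bounds for $\rho$ in a H\"older space and for $\nabla\rho$ in $L^\infty$, follow from \cite[Chapter V]{LSU}. The linear $W^{2,1}_p$ estimates \cite[Chapter IV]{LSU}, applied successively to the equation and to its space derivatives, bound the remaining derivatives. None of these estimates involves $\partial_tw$. In the original time variable, an $L^2$ estimate for the difference of two solutions, together with interpolation, gives uniqueness and continuous dependence. Continuous $w,y$ are then reached by approximation.
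\end{proof}

\begin{theorem}\label{teo:app}
For every smooth $\rho(0)>0$ and every $w(0)\in V_N$, the system \eqref{eq:g1}--\eqref{eq:g3} has a global solution. With $\cE=E+\frac\eta2\|w\|_{L^2}^2+\eta\theta$, it satisfies
\begin{equation}\label{eq:en}
\cE(t)+\int_0^t\cV\le\cE(0)+\eta^2t .
\end{equation}
If $\cE(0)\le E_0+1$, then for $0<t\le1/\eta$
\begin{equation}\label{eq:ric}
\nu B(t)+\int_t^{1/\eta}\cG\le C\big(1+\min\{1/t,B(0)\}\big),
\end{equation}
with $C$ independent of $N$, $\eta$ and $\e$.
\end{theorem}

\begin{proof}
\emph{Local existence.} Let $r=\theta y'/\eta$. Then $\partial_tu=\partial_tw+rX-\theta\partial_tX$, and \eqref{eq:g1} expresses $\partial_tX$ through $w$, $\theta$ and space derivatives of $\rho$ of order at most three. Hence \eqref{eq:g2}--\eqref{eq:g3} is a linear system for $(\partial_tw,r)\in V_N\times\R$. Its matrix is that of the positive definite form
\[
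\eta\|\partial_tw\|_{L^2}^2+\frac\eta\theta r^2+\int\rho|\partial_tw+rX|^2 .
\]
It can thus be written as $(w,y)'=\Phi(w,y,\rho)$. The function $\Phi$ is continuous, and it is bounded when $w$, $y$, $\|\rho\|_{C^3}$ and $\|1/\rho\|_{L^\infty}$ are bounded. By Lemma \ref{lem:par}, Schauder's theorem applies to the integrated equation on a short time interval. The same lemma shows that a solution can be continued as long as $(w,y)$ stays bounded.

\emph{Global existence.} By \eqref{eq:g2} with $v=w$ and \eqref{eq:g3},
\[
\cR(u)=\cR(w)-\theta\cR(X)=-\frac d{dt}\Big(\frac\eta2\|w\|_{L^2}^2+\eta\theta\Big)+\theta y_+^2 .
\]
Since $\theta y_+^2\le\eta^2\sup_{s\ge0}s^2e^{-s}\le\eta^2$, we get \eqref{eq:en}. Next, let $Z=I+y-C\int_0^t\cV$, with the constant $C$ of \eqref{eq:two}. Then \eqref{eq:two} and \eqref{eq:g3} give
\begin{equation}\label{eq:Z}
Z'+c\,\cG+y_+^2\le0 .
\end{equation}
On bounded time intervals, \eqref{eq:en} bounds $w$. It also bounds $y$ from below, because
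\begin{equation}\label{eq:y}
-y=\eta\log\theta\le\eta\theta\le\cE .
\end{equation}
Finally, $y$ is bounded from above because $Z\le Z(0)$ and $I\ge-CE$. The solution is therefore global.

\emph{Proof of \eqref{eq:ric}.} For $t\le1/\eta$ the right-hand side of \eqref{eq:en} is at most $E_0+2$. By \eqref{eq:I} and \eqref{eq:y},
\begin{equation}\label{eq:Zb}
\frac\nu4B-C\le Z\le C_1+C\cG^{1/2}+y_+ .
\end{equation}
Hence \eqref{eq:Z} implies $(Z-C_1)'\le-c(Z-C_1)_+^2$, and so $Z(t)\le C_1+1/(ct)$ whatever the value of $Z(0)$. We also have $Z(t)\le Z(0)\le C(1+B(0))$. We conclude by integrating \eqref{eq:Z} over $(t,1/\eta)$ and using the lower bound in \eqref{eq:Zb}.
\end{proof}

\section{Global existence of weak solutions}\label{sec:main}
We first let $N\to\infty$ and $\eta\to0$ with $\e>0$ fixed, and then we let $\e\to0$. The same compactness argument serves for both limits.

\subsection{Uniform bounds}
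We call $(\rho,u)$ \emph{admissible} on a time interval if it satisfies there items (1), (2), (4) of Definition \ref{def:ws} with its own initial values, if $\nabla^2\rho^\sigma\in L^{3/2}(Q)$ for all $Q$, and if
\begin{equation}\label{eq:renmass}
\partial_t\chi(\rho)=-\chi'(\rho)\big(u\cdot\nabla\rho+\rho\dive u\big)\qquad\text{whenever }\chi'\in\cC .
\end{equation}
For such a pair $\Sigma$ is a function, and it vanishes a.e.\ on $\{\rho=0\}$.

We consider pairs $(\rho_n,u_n)$, admissible on $[0,n]$, and drag coefficients $\e_n\to\e\in[0,1]$. Writing $m_n=\rho_nu_n$, we assume that $(\rho_n,m_n)(0)\to(\rho^0,m^0)$ in $L^1$, and that on $[0,n]$
\begin{gather}
E_n(t)+\int_0^t\cV_n\le E_0+o(1),\qquad\int_t^n\cG_n\le C\Big(1+\frac1t\Big),\label{eq:B1}\\
\Big|\int(m_n(t)-m_n(t'))\cdot v\Big|\le C_v|t-t'|^{1/4}+o(1)\qquad\text{for }|t-t'|\le1 .\label{eq:B2}
\end{gather}
Here $v$ is any trigonometric polynomial, and the terms $o(1)$ are uniform in time.

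We list some consequences, omitting the index $n$. Let $Q_+=Q\cap\{\rho>0\}$ and $\Gamma=|\bS|+|\nabla^2\rho^\sigma|+|\nabla\xi|^2$. From \eqref{eq:B1} and \eqref{eq:S2},
\begin{equation}\label{eq:ub1}
\Big\|\frac\Gamma{\rho^{a_*}+\rho^{\sigma/2}}\Big\|_{L^2(Q_+)}+\|\sqrt{\rho b}\,\nabla u\|_{L^2(Q_+)}+\|(\rho^\sigma b)^{1/4}q\|_{L^4(Q_+)}\le C_Q .
\end{equation}
Moreover, for every $\delta>0$,
\begin{equation}\label{eq:ub2}
\|\rho^\gamma\|_{L^{5/3}(Q)}\le C_Q,\qquad\|\sqrt\rho\,u\|_{L^{7/3}(Q\cap\{\rho\ge\delta\})}\le C_{Q,\delta}.
\end{equation}
The first bound holds because $(\rho^{\gamma/2}-1)_+$ is bounded in $L^\infty_tL^2_x\cap L^2_tH^1_x\subset L^{10/3}(Q)$. For the second, take $\zeta\in\cC$ supported in $[\delta/2,2R]$, equal to $\sqrt s$ on $[\delta,R]$, and such that $|\zeta|+s|\zeta'|\le C\sqrt s$. By \eqref{eq:grad},
\[
|\nabla(\zeta(\rho)u)|\le C\,\mathbf 1_{\{\rho\ge\delta/2\}}\big(\sqrt\rho\,|\nabla u|+\sqrt\rho\,|u||q|\big).
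\]
Thus $\zeta(\rho)u$ is bounded in $L^\infty_tL^2_x$ and in $L^2_tW^{1,4/3}_x\subset L^2_tL^{12/5}_x$, uniformly in $R$. We interpolate and let $R\to\infty$.

\subsection{Convergence Lemma}
\begin{lemma}\label{lem:conv}
Under the above assumptions there is a pair $(\rho,u)$, admissible on $[0,\infty)$ and with initial values $(\rho^0,m^0)$, which satisfies \eqref{eq:B1}--\eqref{eq:B2} on $[0,\infty)$ without the terms $o(1)$. Along a subsequence, the following hold on every $Q$.
\begin{enumerate}
\item $\rho_n\to\rho$ a.e.\ and in $C([0,T];L^p)$ for $p<3\sigma$, $m_n\to\rho u$ in $L^1$, and $u_n\to u$ a.e.\ on $\{\rho>0\}$.
\item $\chi(\rho_n)\sqrt{\rho_n}\,u_n\to\chi(\rho)\sqrt\rho\,u$ in $L^2$, if $\chi$ is bounded, continuous and vanishes near $0$.
\item $\nabla\xi_n\to\nabla\xi$ in $L^2$, and $\Sigma_n\weakto\Sigma$ in $L^{3/2}$.
\item $\zeta(\rho_n)\nabla u_n\weakto\zeta(\rho)\nabla u$ and $\zeta(\rho_n)\Sigma_n\weakto\zeta(\rho)\Sigma$ in $L^2$, for all $\zeta\in\cC$.
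\end{enumerate}
\end{lemma}

\begin{proof}
We use repeatedly that weak convergence in $L^p$, $1<p<\infty$, is preserved under multiplication by a bounded sequence which converges a.e.

\emph{Density and momentum.} By \eqref{eq:basic}, $\rho_n(t)$ stays in a compact subset of $L^p$ for $p<3\sigma$, and $\partial_t\rho_n$ is bounded in $L^\infty_tW^{-1,3/2}_x$. The Arzel\`a-Ascoli theorem gives the convergence of $\rho_n$. Together with \eqref{eq:B2}, it also gives $m_n\to m$ in $C([0,T];L^{3/2}_w)$. The initial values, the continuity equation and \eqref{eq:B2} pass to the limit. The kinetic energy is the supremum of $\int m\cdot v-\rho|v|^2/2$ over smooth $v$, so $E(\rho,m)(t)\le\liminf E_n(t)$ for every $t$. In particular $m=0$ a.e.\ on $\{\rho=0\}$. We set $u=m/\rho$ on $\{\rho>0\}$ and $u=0$ elsewhere.

Let $\zeta\in\cC$ satisfy $0\le\zeta\le1$ and $\zeta=1$ on $[\delta,1/\delta]$. By \eqref{eq:grad} and \eqref{eq:ub1}, $\zeta(\rho_n)m_n$ is bounded in $L^1(\tau,T;W^{1,1})$, while $\|(1-\zeta(\rho_n))m_n\|_{L^\infty_tL^1_x}\le C\sqrt\delta$. Hence $m_n$ is approximated in $L^1(Q)$ by its mollifications in space, uniformly in $n$. For a fixed mollifier these converge strongly, so $m_n\to m$ in $L^1(Q)$. This proves (1), and (2) follows from \eqref{eq:ub2} and Vitali's theorem.

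\emph{Gradients and stress.} Let $\mathcal T$ be a weak limit of $\sqrt{\rho_nb(\rho_n)}\,\nabla u_n$ in $L^2$. We define $\nabla u=\mathcal T/\sqrt{\rho b(\rho)}$ on $\{\rho>0\}$ and $\nabla u=0$ elsewhere. This gives the first part of (4).

The sequence $\rho_n^{a_*}+\rho_n^{\sigma/2}$ is bounded in $L^6(Q)$ and tends to zero in $L^2(Q\cap\{\rho=0\})$. By \eqref{eq:ub1},
\begin{equation}\label{eq:Gamma}
\Gamma_n\text{ is bounded in }L^{3/2}(Q),\qquad\Gamma_n\to0\text{ in }L^1(Q\cap\{\rho=0\}).
\end{equation}
Thus $\nabla^2\rho_n^\sigma\weakto\nabla^2\rho^\sigma$ in $L^{3/2}$. Since $\rho_n^\sigma\to\rho^\sigma$ in $L^{3/2}$, interpolation shows that $\nabla\rho_n^\sigma=\sigma\rho_n^{\sigma/2}\nabla\xi_n$ converges strongly. Along a subsequence, $\nabla\xi_n\to\nabla\xi$ a.e.\ on $\{\rho>0\}$, and by \eqref{eq:Gamma} the convergence holds in $L^2(Q)$.

Any weak limit of $\bS_n$ in $L^{3/2}$ equals $\bA(\rho)Du$ on $\{\rho>0\}$, by the first part of (4), and it vanishes on $\{\rho=0\}$, by \eqref{eq:Gamma}. The pressure converges in $L^{3/2}$ by \eqref{eq:ub2}. This proves (3). It also completes (4), since $\zeta(\rho_n)\Sigma_n$ is bounded in $L^2$.

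\emph{Properties of the limit.} By (2)--(4) we can pass to the limit in \eqref{eq:grad} and \eqref{eq:renmass}. To obtain \eqref{eq:B1}, insert a factor $\zeta(\rho_n)^2\le1$ in the integrands of $\cV_n$ and $\cG_n$, and use weak lower semicontinuity and Fatou's lemma on $Q$. Then let $\zeta\uparrow1$ and exhaust the time interval.
\end{proof}

\subsection{The truncated momentum equation}
\begin{lemma}\label{lem:drag}
For every $\e\in(0,1]$ there is an admissible pair on $[0,\infty)$, with initial values $(\rho^0,m^0)$, which satisfies \eqref{eq:B1}--\eqref{eq:B2} without the terms $o(1)$ and with constants independent of $\e$. If $\chi'\in\cC$, then
\begin{equation}\label{eq:chi}
\partial_t(\chi\rho u)+\dive\big(\chi(\rho u\otimes u-\Sigma)\big)+\chi'\big(\rho^2u\dive u+\Sigma\nabla\rho\big)=-\chi F .
\end{equation}
If $\zeta\in\cC$ and $\Theta\in C_c^\infty(\R^d)$, then
\begin{equation}\label{eq:trunc}
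\mathcal L_{\zeta,\Theta}(\rho,u)=-\zeta\,\Sigma:(\nabla^2\Theta\,\nabla u)-\zeta F\cdot\nabla\Theta,
\end{equation}
where
\[
\mathcal L_{\zeta,\Theta}(\rho,u):=\partial_t(\zeta\rho\Theta)+\dive\big(\zeta(\rho\Theta u-\Sigma\nabla\Theta)\big)+\zeta'\big(\rho^2\Theta\dive u+\nabla\Theta\cdot\Sigma\nabla\rho\big).
\]
Both identities hold in the sense of distributions on $(0,\infty)\times\T$. The functions $\chi,\chi',\zeta,\zeta'$ are evaluated at $\rho$, and $\Theta,\nabla\Theta,\nabla^2\Theta$ at $u$. Under \eqref{A2} with $\alpha=1$, the pair also satisfies \eqref{eq:smoothing}.
\end{lemma}

\begin{proof}
\emph{Step 1: the data.} Truncate $\rho^0$ between $1/n$ and $n$, and mollify the result at a sufficiently small scale. This gives smooth $\rho_n^0>0$ with $\rho_n^0\to\rho^0$ in $L^\gamma$, $\xi(\rho_n^0)\to\xi(\rho^0)$ in $H^1$, and
\[
\limsup_n\|\nabla\sqrt{\rho_n^0}\|_{L^2}\le\|\nabla\sqrt{\rho^0}\|_{L^2}\le\infty .
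\]
Choose $N_n\ge n$ and $w_n^0\in V_{N_n}$ such that $\sqrt{\rho_n^0}\,w_n^0\to m^0/\sqrt{\rho^0}$ in $L^2$, the quotient being zero on the vacuum. Then choose $\eta_n\le1/n$ so small that
\[
\eta_n\|w_n^0\|_{L^2}^2+e^{-2/\eta_n}B_n(0)\to0 .
\]
The corresponding solutions of Theorem \ref{teo:app} satisfy $m_n(0)\to m^0$ in $L^1$ and $\cE_n(0)\to E_0$. Hence \eqref{eq:B1} holds for large $n$, and $\eta_n\|w_n\|_{L^2}\le C\sqrt{\eta_n}$ on $[0,n]$.

\emph{Step 2: the limit $n\to\infty$.} For $v\in V_{N_n}$, equation \eqref{eq:g2} reads
\begin{equation}\label{eq:gal}
\frac d{dt}\int(m_n+\eta_nw_n)\cdot v=\int(\rho_nu_n\otimes u_n-\Sigma_n):\nabla v-F_n\cdot v .
\end{equation}
After moving the Laplacian in \eqref{eq:K} onto $v$, we see that the right-hand side is bounded by $C_v(1+\cV_n^{3/4})$. This gives \eqref{eq:B2}, so Lemma \ref{lem:conv} applies.

Since $\e$ is fixed, $\rho_n^{1/4}u_n$ is bounded in $L^4(Q)$. By H\"older's inequality, $\rho_n|u_n|^2$ and $\rho_n|u_n|^3$ are bounded in $L^{3/2}(Q)$ and $L^{6/5}(Q)$ respectively, and both tend to zero in $L^1(Q\cap\{\rho=0\})$. Therefore the convective term and the drag converge in $L^1(Q)$, and \eqref{eq:gal} yields
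\begin{equation}\label{eq:drag}
\partial_t(\rho u)+\dive(\rho u\otimes u-\Sigma)=-F .
\end{equation}
If $\alpha=1$, then $b=1$ and $B_n=4\|\nabla\sqrt{\rho_n}\|_{L^2}^2$. Moreover $\nabla^2\xi_n=\rho_n^{\sigma/2}(\nabla q_n+\frac\sigma2q_n\otimes q_n)$. Hence \eqref{eq:smoothing} follows from \eqref{eq:ric} by weak lower semicontinuity.

\emph{Step 3: proof of \eqref{eq:chi}.} On the part of $Q$ where $\rho$ lies in a given compact subset of $(0,\infty)$, we have $u,\nabla\rho\in L^4$ and $\nabla u,\Sigma\in L^2$. Thus $\nabla\chi(\rho)\in L^4(Q)$ and, by \eqref{eq:renmass}, $\partial_t\chi(\rho)\in L^2(Q)$. On the other hand, $\rho u=\rho^{3/4}\rho^{1/4}u\in L^2(Q)$, $\rho u\otimes u-\Sigma\in L^{3/2}(Q)$ and $F\in L^1(Q)$. By mollification we may therefore test \eqref{eq:drag} with $\chi(\rho)\varphi$, for $\varphi\in C_c^\infty(Q;\R^d)$. Using \eqref{eq:renmass} we obtain \eqref{eq:chi}.

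\emph{Step 4: proof of \eqref{eq:trunc}.} Take $\zeta_1,\zeta_2\in\cC$ with $\zeta_1=1$ near the support of $\zeta$ and $\zeta_2=1$ near that of $\zeta_1$. By \eqref{eq:grad}, both $v=\zeta_1(\rho)u$ and $\zeta_2(\rho)u$ belong to $L^2(\tau,T;H^1)$. Hence $\dive(v\otimes u)=\dive(v\otimes\zeta_2(\rho)u)\in L^1(Q)$. With $\chi(s)=\zeta_1(s)/s$, identity \eqref{eq:chi} becomes
\[
\partial_tv=\dive P+f,\qquad P=\chi\Sigma\in L^2(Q),\quad f\in L^1(Q).
\]
Almost everywhere on the set where $\rho$ belongs to the support of $\zeta$,
\begin{equation}\label{eq:Pf}
v=u,\quad\nabla v=\nabla u,\quad P=\frac\Sigma\rho,\quad f=-(u\cdot\nabla)u+\frac{\Sigma\nabla\rho}{\rho^2}-\frac F\rho .
\end{equation}
Let $z=\rho\zeta(\rho)\in L^\infty(Q)\cap H^1(Q)$. We mollify the equation for $v$ and multiply it by $z\nabla\Theta(v_r)$, where $v_r$ is the mollified function. Along a subsequence, and locally in time, this multiplier converges to $z\nabla\Theta(v)$ in $L^2_tH^1_x$ and boundedly a.e. In the limit,
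\[
\partial_t(z\Theta(v))=\Theta(v)\partial_tz+\dive\big(zP\nabla\Theta(v)\big)-P:\nabla\big(z\nabla\Theta(v)\big)+zf\cdot\nabla\Theta(v).
\]
We insert \eqref{eq:Pf} and $\partial_tz=-u\cdot\nabla z-(z+\rho^2\zeta')\dive u$. The two terms $\pm\rho^{-1}\zeta\,\nabla\Theta\cdot\Sigma\nabla\rho$ cancel, and \eqref{eq:trunc} follows.
\end{proof}

\subsection{Proof of the main Theorem}
\begin{proof}[Proof of Theorem \ref{teo:main}]
Let $(\rho_n,u_n)$ be given by Lemma \ref{lem:drag} with $\e_n=1/n$, and let $(\rho,u)$ be a limit provided by Lemma \ref{lem:conv}. It satisfies items (1), (2), (4) and (5) of Definition \ref{def:ws}. If $\alpha=1$, it satisfies \eqref{eq:smoothing} by lower semicontinuity. It remains to prove the momentum equation.

We have $\|F_n\|_{L^1(Q)}\le C_Q\e_n^{1/4}\to0$. By Lemma \ref{lem:conv} we can pass to the limit in \eqref{eq:chi} whenever $\chi$ vanishes near $0$. Indeed, the convective term converges by (2), and each term containing $\chi'$ is the product of a weakly and a strongly convergent sequence in $L^2$. In particular,
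\begin{equation}\label{eq:high}
(\rho,u)\text{ satisfies \eqref{eq:chi} with }\chi=1-\kappa\text{ and }F=0 .
\end{equation}
We claim that the same is true for $\chi=\kappa$.

Fix $\phi\in C_c^\infty(Q)$ and $l\in\{1,\dots,d\}$. For $\delta\in(0,\frac12)$ and $M\ge1$ we take
\[
\zeta(s)=\kappa(s)-\kappa(s/\delta),\qquad\Theta(v)=v_l\,\kappa(|v|/M).
\]
Then $\zeta$ is supported in $[\delta/2,1]$, and
\[
|\Theta(v)|\le\min\{|v|,M\},\qquad|\nabla\Theta|\le C,\qquad|\nabla^2\Theta|\le C/M .
\]
By \eqref{eq:ub1} and $a_*<\gamma$, on the set $Q\cap\{0<\rho\le1\}$ we have
\begin{equation}\label{eq:low}
\|\rho^{-a_*}\Sigma\|_{L^2}+\|\rho^{\frac{1+a}2}\nabla u\|_{L^2}+\|\rho^{\frac{\sigma+a}4}q\|_{L^4}\le C_Q ,
\end{equation}
and the same bound holds for each $(\rho_n,u_n)$. Let $\lambda=(1-a)/2>0$. Since $a_*\ge a$, on $\{\delta/2\le\rho_n\le1\}$
\[
|\Sigma_n||\nabla u_n|\le C\delta^{-\lambda}\big(\rho_n^{-a_*}|\Sigma_n|\big)\big(\rho_n^{\frac{1+a}2}|\nabla u_n|\big).
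\]
Hence the right-hand side of \eqref{eq:trunc} has norm at most $C_Q\delta^{-\lambda}/M+o(1)$ in $L^1(Q)$. For fixed $\delta$ and $M$, the left-hand side converges by Lemma \ref{lem:conv}. Consequently
\begin{equation}\label{eq:err1}
|\langle\mathcal L_{\zeta,\Theta}(\rho,u),\phi\rangle|\le C_\phi\frac{\delta^{-\lambda}}M .
\end{equation}

Now write $\zeta'(s)=\kappa'(s)-\delta^{-1}\kappa'(s/\delta)$. Let $Q_\delta=Q\cap\{0<\rho\le\delta\}$ and $r_\delta=|Q_\delta|+\delta$, so that $r_\delta\to0$ as $\delta\to0$. The contribution of the second part of $\zeta'$ to $\langle\mathcal L_{\zeta,\Theta}(\rho,u),\phi\rangle$ is at most
\begin{equation}\label{eq:err2}
C_\phi\iint_{Q_\delta}\big(M\rho|\nabla u|+|\Sigma||q|\big)\le C_\phi\big(M\delta^\lambda r_\delta^{1/2}+r_\delta^{1/4}\big).
\end{equation}
Here we used \eqref{eq:low}, H\"older's inequality and $a_*\ge(\sigma+a)/4$. We choose
\[
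M=\delta^{-\lambda}r_\delta^{-1/4}.
\]
Then $M\to\infty$ as $\delta\to0$, and the right-hand sides of \eqref{eq:err1} and \eqref{eq:err2} are $O(r_\delta^{1/4})$.

In the remaining terms of $\mathcal L_{\zeta,\Theta}(\rho,u)$ we have, pointwise, $\zeta(\rho)\to\kappa(\rho)\mathbf 1_{\{\rho>0\}}$, $\Theta(u)\to u_l$ and $\nabla\Theta(u)\to e_l$. The integrands are dominated by a multiple of
\[
\rho|u|+\rho|u|^2+|\Sigma|+|\kappa'(\rho)|\big(|u||\nabla u|+|\Sigma||\nabla\rho|\big)\in L^1(Q).
\]
Since $\Sigma=0$ a.e.\ on $\{\rho=0\}$, in the limit we obtain the $l$-th component of \eqref{eq:chi} with $\chi=\kappa$ and $F=0$. This proves the claim.

We add this identity to \eqref{eq:high}. The terms containing $\kappa'$ cancel, and we get
\[
\partial_t(\rho u)+\dive(\rho u\otimes u-\Sigma)=0\qquad\text{in }\mathcal D'((0,\infty)\times\T).
\]
By the energy inequality, \eqref{eq:basic} and \eqref{eq:S2}, all the integrands in item (3) of Definition \ref{def:ws} are integrable up to $t=0$. Since $\rho u$ is weakly continuous in time and equals $m^0$ at $t=0$, a cut-off in time gives item (3).
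\end{proof}

\end{document}
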